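# Ising model and random walk on planar graphs at the Euclidean critical temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the ferromagnetic Ising model on a planar graph with simple random walk on the same graph. On every planar triangulation, at the critical coupling of the triangular lattice, the two-point function is at least $e^{-CR}$, where $R$ is the effective resistance and $C$ is an absolute constant. No symmetry, regular embedding or bound on the vertex degrees is assumed. In particular, every transient triangulation is magnetized at this coupling, and the coupling cannot be lowered. The same holds for quadrangulations at Onsager's critical point, and under an angle condition for general couplings. We also prove a dual upper bound, which gives uniqueness of the Gibbs measure on recurrent tilings with small degrees.

## 1. Introduction

The critical points of the Ising model on the triangular, square and hexagonal lattices are found by duality and exact computation. Such computations are in general unavailable on hyperbolic or irregular planar graphs. Li [14] described the infinite spin clusters on regular triangulations of the hyperbolic plane in terms of random-cluster thresholds. That paper points out that little is known quantitatively about where the phases lie.

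For site percolation, Benjamini and Schramm [2] predicted that the Euclidean critical value $\frac12$ remains meaningful on general planar graphs. Benjamini [1] made the following two conjectures.

**Conjecture 1.1.** Site percolation at $p=\frac12$ on a transient triangulation of the disk with bounded degrees has an infinite cluster.

**Conjecture 1.2.** Tile a square by squares, at most three meeting at any point, and color them by fair coins. The probability of a black left–right crossing is bounded below by an absolute constant.

Conjecture 1.1 was recently proved by Li [15], through an inequality between connection probabilities and effective conductance. The argument rests on the symmetry between the two colors. The random-cluster representation of the Ising model has no such symmetry on a general triangulation.

We prove the Ising analogues of both conjectures, with no bound on the vertex degrees. The role of $\frac12$ is played by $J=\frac14\log 3$, the critical coupling of the triangular lattice. Both statements follow from a finite-volume inequality between spin correlations and effective resistance.

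The closest earlier work on the Ising model is that of Lis [16, 17]. He introduced the angle conditions (2.1) and (3.1) below, and used the Kac–Ward operator to exclude a phase transition when they hold with room to spare. We work at the endpoint, where the Euclidean lattices are critical and the behavior depends on the large-scale geometry of the graph. Estimates at criticality were obtained in terms of extremal length on the square lattice [5], on isoradial graphs [6], and on s-embeddings under geometric hypotheses [3, 18]. Our estimates use no embedding.

Our main tool is the primitive of the squared Kadanoff–Ceva fermion [11]. It was introduced by Smirnov [21] and Chelkak–Smirnov [6], who showed that on isoradial graphs it is subharmonic on one lattice and superharmonic on the other. For general planar graphs, including a maximum principle, see [3, 4]. We observe that one of these two inequalities survives under Lis's condition, and that one inequality is enough. To pass from boundary points to arbitrary points we use an inequality for branched double covers, proved with the XOR Ising variables.

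The paper is organized as follows. Sections 2 and 3 state the results for graphs with small faces and with small degrees. Section 4 introduces the fermionic function, and Section 5 treats two vertices on a common face. Sections 6 and 7 prove the two main theorems, and Section 8 proves their consequences. Appendix A contains a deterministic lemma about flows.

## 2. Ising model on planar graphs with small faces

Graphs may have loops and multiple edges. The Ising measure on a finite graph, with couplings $J_e\ge0$, is proportional to $\exp(\sum_eJ_e\sigma_e)$, where $\sigma_{ww'}=\sigma_w\sigma_{w'}$. We write $R(u,v)$ for the effective resistance when every edge has resistance one.

A face $f$ satisfies the **face condition** if
$$\sum_{e\in\partial f}\arctan\big(e^{-2J_e}\big)\le\frac\pi2, \tag{2.1}$$
where edges are counted with multiplicity. For constant couplings and faces with at most $k$ sides, this holds when $J\ge J_k$, where
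$$e^{-2J_k}=\tan\frac{\pi}{2k}.$$
The numbers $J_3=\frac14\log3$, $J_4=\frac12\log(1+\sqrt2)$ and $J_6=\frac12\log(2+\sqrt3)$ are the critical couplings of the triangular, square and hexagonal lattices.

**Theorem 2.1.** For every $M\ge1$ there is $C<\infty$ with the following property. Let $G$ be a finite connected graph embedded in the sphere, with couplings in $[M^{-1},M]$, such that every face satisfies (2.1). Then for all vertices $u,v$,
$$\langle\sigma_u\sigma_v\rangle\ge e^{-CR(u,v)}.$$

A **tiling** is an infinite connected graph embedded in the Euclidean or hyperbolic plane, such that every compact set meets finitely many edges and every face is a disk bounded by a cycle. Let $\langle\cdot\rangle^+$ denote the "$+$" state.

**Corollary 2.2.** Let $G$ be a tiling whose faces have at most $k$ sides, and let $J\ge J_k$. Then
$$\langle\sigma_v\rangle^+\ge e^{-C_kR(v,\infty)}.$$
If $G$ is transient, then the Gibbs measure is not unique, and with positive probability the wired random-cluster representation has an infinite cluster.

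**Corollary 2.3.** Tile the unit square by finitely many squares, at most three meeting at any point. Join two squares if they share a segment. Add vertices $u$ and $v$, joined to the squares along the left and right sides respectively. At $J=J_3$ we have $\langle\sigma_u\sigma_v\rangle\ge c$ for an absolute constant $c>0$.

Equivalently, the random-cluster model with the two sides separately wired has a left–right crossing with probability at least $c$.

For $k=3,4,6$, the inequality of Theorem 2.1 fails at every $J<J_k$. Indeed, on the corresponding lattice, correlations then decay exponentially while resistances grow logarithmically. For triangulations, the qualitative statement is sharp too.

**Proposition 2.4.** For every $J<J_3$ there is a non-amenable triangular tiling, with all degrees 6 or 7, on which the Gibbs measure at coupling $J$ is unique.

We do not claim a converse to Corollary 2.2, and our method gives no new result on site percolation itself.

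## 3. Ising model on planar graphs with small degrees

In this section the graph is denoted by $\Gamma$ and its couplings by $K_e$. A vertex $x$ satisfies the **vertex condition** if
$$\sum_{e\ni x}\arctan(\tanh K_e)\le\frac\pi2. \tag{3.1}$$
For constant couplings and degree at most $k$, this holds when $\tanh K\le\tan\frac\pi{2k}$.

**Theorem 3.1.** For every $M\ge1$ there is $C<\infty$ with the following property. Let $\Gamma$ be a finite connected planar graph with couplings in $[M^{-1},M]$, and let $a\ne b$ be vertices. Suppose that every vertex other than $a,b$ satisfies (3.1). Then
$$\langle\sigma_a\sigma_b\rangle\le\min\Big\{\tanh\frac{C}{R(a,b)},\ 2e^{-R(a,b)/C}\Big\}.$$

**Corollary 3.2.** On a recurrent tiling with degrees at most $k$, the Gibbs measure is unique whenever $0\le\tanh K\le\tan\frac\pi{2k}$.

For $k=3,4,6$ the range cannot be enlarged, as the hexagonal, square and triangular lattices show.

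## 4. Order–disorder correlations

From now on, $A$ and $C$ denote constants that depend only on $M$ and may change from line to line. We use the following standard facts; see [10, 11] and [9, Chapter 3].

* **Griffiths' inequalities.** Correlations are nonnegative and increase with the couplings, and $\langle\sigma_e\sigma_{e'}\rangle\ge\langle\sigma_e\rangle\langle\sigma_{e'}\rangle$. Deleting an edge or splitting a vertex lowers correlations.
* **Random-cluster representation.** The correlation $\langle\sigma_u\sigma_v\rangle$ is the probability that $u$ and $v$ are connected. Each edge $e$ is open with probability at least $\tanh J_e$. Wired boundary conditions dominate all others.
* **Kramers–Wannier duality.** For an edge set $\gamma$ of a connected plane graph $G$, put $\mu_\gamma=\exp(-2\sum_{e\in\gamma}J_e\sigma_e)$. If the dual edges of $\gamma$ have odd degree exactly at the faces $a$ and $b$, then $\langle\mu_\gamma\rangle_G=\langle\sigma_a\sigma_b\rangle_{G^*}$, where $\tanh K_{e^*}=e^{-2J_e}$.

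Duality exchanges (2.1) and (3.1).

Let $G$ be a finite connected plane graph without bridges, with couplings in $[M^{-1},M]$. Fix a vertex $o$ and a face $a$ incident to $o$. For a face $f\neq a$, call $\gamma$ an *$f$-set* if its dual edges have odd degree exactly at $a$ and $f$. An *$a$-set* is one whose dual edges have even degree everywhere. Put
$$X_\gamma(w)=\langle\sigma_o\sigma_w\mu_\gamma\rangle .$$
Two $f$-sets differ by an edge cut. Flipping the spins on one side of that cut shows that $X_\gamma(w)^2$ depends only on $f$ and $w$.

Fix a face $f$ and an $f$-set $\gamma$. Let $w_0,e_0,w_1,\dots,e_{d-1},w_d=w_0$ be the boundary walk of $f$, and let $f_j$ be the other face at $e_j$. Write
$$X_j=X_\gamma(w_j),\qquad S_j=\sinh 2J_{e_j},\qquad C_j=\cosh2J_{e_j}.$$
Let $\varepsilon_j=-1$ if $e_j\in\gamma$, and $\varepsilon_j=1$ otherwise. If $f\ne a$, then
$$\textstyle\prod_j\varepsilon_j=-1. \tag{4.1}$$

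**Lemma 4.1.** There is a function $h$ on the vertices and faces of $G$ such that $h(a)=0$ and $h(w)-h(f)=X_\gamma(w)^2$ whenever $w$ is incident to $f$. Moreover,
$$\delta_j:=h(f_j)-h(f)=2\varepsilon_jC_jS_jX_jX_{j+1}-S_j^2\,(X_j^2+X_{j+1}^2). \tag{4.2}$$

*Proof.* The set $\gamma'=\gamma\triangle\{e_j\}$ is an $f_j$-set, and $\mu_{\gamma'}=\mu_\gamma(C_j-\varepsilon_jS_j\sigma_{e_j})$. Hence
$$X_{\gamma'}(w_j)=C_jX_j-\varepsilon_jS_jX_{j+1},\qquad X_{\gamma'}(w_{j+1})=C_jX_{j+1}-\varepsilon_jS_jX_j. \tag{4.3}$$
Since $C_j^2-S_j^2=1$, both $X_j^2-X_{\gamma'}(w_j)^2$ and $X_{j+1}^2-X_{\gamma'}(w_{j+1})^2$ equal the right side of (4.2). So the prescribed increments sum to zero around each quadrilateral $w_j,f,w_{j+1},f_j$. These quadrilaterals tile the sphere, and therefore $h$ exists. $\square$

**Lemma 4.2.**

I. If $f\ne a$ and $\delta_j\ge0$ for all $j$, then $X_j=0$ for all $j$.

II. Every face $f$ is joined to $a$ by a dual path on which $h\le h(f)$. If $f\ne a$, then $h(f)>0$.

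*Proof.* By (4.1), the product of the numbers $\varepsilon_jX_jX_{j+1}$ is nonpositive, so one of them is nonpositive. For that $j$, (4.2) forces $X_j=X_{j+1}=0$. Then $\delta_{j+1}=-S_{j+1}^2X_{j+2}^2$, so $X_{j+2}=0$, and so on. This proves I.

Let $U$ be the dual component of $\{h\le h(f)\}$ containing $f$, and suppose that $a\notin U$. At a face minimizing $h$ on $U$, all $\delta_j$ are nonnegative, so by I they all vanish. Every neighbor of a minimizer is thus a minimizer in $U$, which forces $a\in U$. This contradiction proves the first assertion of II, and shows that $h\ge0$ on faces.

Suppose that $h(f)=0$ with $f\ne a$. By I, the $X_j$ vanish at each face before $a$ on a shortest dual path from $f$ to $a$. By (4.3), $X_{\gamma'}(w)=0$ for some $a$-set $\gamma'$ and vertex $w$. This is impossible, since $|X_{\gamma'}(w)|=\langle\sigma_o\sigma_w\rangle>0$. $\square$

Put $c_e=1/\sinh 2J_e$. For $f\ne a$ define
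$$D(f)=\max_j\frac{|\delta_j|}{h(f)}.$$

**Lemma 4.3.** Suppose that $f\ne a$ satisfies (2.1). Then
$$\sum_jc_{e_j}\delta_j\le0,\qquad D(f)\le A, \tag{4.4}$$
and every vertex $w$ of $f$ satisfies
$$0\le\log h(w)-\log h(f)\le A\,D(f). \tag{4.5}$$

*Proof.* Let $\theta_j=2\arctan e^{-2J_{e_j}}\in(0,\pi/2)$. Then $S_j=\cot\theta_j$, $C_j=1/\sin\theta_j$, and $\Theta:=\sum_j\theta_j\le\pi$. Let $y_j$ solve $y''=-y$ on $[0,\theta_j]$, with $y_j(0)=X_j$ and $y_j(\theta_j)=\varepsilon_jX_{j+1}$. Integration by parts gives
$$\int_0^{\theta_j}(y_j'^2-y_j^2)=\cot\theta_j\,(X_j^2+X_{j+1}^2)-\frac{2\varepsilon_jX_jX_{j+1}}{\sin\theta_j}=-c_{e_j}\delta_j .$$
Concatenate the functions $\varepsilon_0\cdots\varepsilon_{j-1}y_j$. By (4.1), we obtain a continuous function $y$ on $[0,\Theta]$ with $y(\Theta)=-y(0)$. Its Fourier frequencies are odd multiples of $\pi/\Theta\ge1$, so $\int y'^2\ge\int y^2$. This is the first inequality in (4.4). The second follows from it, because $\delta_j\ge-h(f)$ and the degree of $f$ is bounded in terms of $M$.

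The proof of Lemma 4.2 I shows that the quadratic forms (4.2) have no common nontrivial zero when (4.1) holds. The degree and the couplings range over a compact set, so by homogeneity $\sum_jX_j^2\le A\max_j|\delta_j|$. Now (4.5) follows from $h(w_j)=h(f)+X_j^2$. $\square$

## 5. Two vertices on a common face

For vertices $a\neq b$ of a graph $\Gamma$, define the effective coupling and the effective conductance by
$$\mathcal K(\Gamma)=\operatorname{artanh}\langle\sigma_a\sigma_b\rangle=\frac12\log\frac{Z^{++}}{Z^{+-}},\qquad \mathcal C(\Gamma)=\frac1{R(a,b)} .$$
Here $Z^{+\pm}$ is the partition function with $\sigma_a=1$ and $\sigma_b=\pm1$. Both quantities are additive when graphs are glued in parallel at $a$ and $b$.

**Proposition 5.1.** Let $\Gamma$ be a finite plane graph with couplings in $[M^{-1},M]$, and let $a,b$ lie on a common face. If all other vertices satisfy (3.1), then $\mathcal K(\Gamma)\le C\,\mathcal C(\Gamma)$.

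*Proof.* An edge joining $a$ to $b$ adds at most $M$ to $\mathcal K$ and adds $1$ to $\mathcal C$, so we may remove all such edges. We may also remove loops. If $a$ and $b$ are now disconnected there is nothing to prove, and otherwise we keep only their component.

Write $\tau=\langle\sigma_a\sigma_b\rangle$. We shall prove
$$-\log(1-\tau^2)\le C\,\mathcal C(\Gamma). \tag{5.1}$$
This suffices. Applied to $n$ parallel copies of $\Gamma$, it gives $2\log\cosh(n\mathcal K)\le Cn\,\mathcal C$, and we let $n\to\infty$.

Let $G=\Gamma^*$ carry the dual couplings, and let $o$ be the vertex of $G$ corresponding to the common face. Then $G$ has no bridges, and $a,b$ are faces incident to $o$. Every face in $I:=\{\text{faces}\}\setminus\{a,b\}$ satisfies (2.1). Let $h$ be as in Lemma 4.1. By duality,
$$h(o)=1,\qquad h(b)=1-\tau^2 .$$
Let $\psi:V(\Gamma)\to[0,1]$ be harmonic on $I$ for unit conductances, with $\psi(a)=0$ and $\psi(b)=1$. Then $\sum_e|\nabla\psi(e)|^2=\mathcal C$. The function $\chi=\min(\psi,1-\psi)$ vanishes at $a$ and $b$, and $|\nabla\chi|\le|\nabla\psi|$.

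*Step 1: an energy estimate.* We claim that
$$\sum_{f\in I}\chi(f)^2D(f)^2\le C\,\mathcal C. \tag{5.2}$$
This is Moser's logarithmic estimate for positive superharmonic functions. Multiply the first inequality of (4.4) by $\chi(f)^2/h(f)$ and sum over $I$. With $\chi^2/h:=0$ at $a$, summation by parts gives
$$0\le\sum_ec_e\,\nabla h(e)\,\nabla(\chi^2/h)(e)=\sum_ec_e\big(|\nabla\chi(e)|^2-P_e\big).$$
Here $P_e=0$ if $e$ borders $a$. Otherwise, if $f,g$ are the faces at $e$ and $t=h(g)/h(f)$, then
$$P_e=\frac{(\chi(f)\,t-\chi(g))^2}{t},$$
an expression symmetric in $f$ and $g$. It follows that $\sum_eP_e\le C\,\mathcal C$.

Let $f\in I$, and let $g$ be its neighbor across $e$. By (4.4) we have $t\le A+1$. Writing $\chi(f)(t-1)=(\chi(f)t-\chi(g))+(\chi(g)-\chi(f))$, we get
$$\chi(f)^2(t-1)^2\le2(A+1)P_e+2|\nabla\chi(e)|^2 .$$
This also holds when $g=a$, where $t=0$ and $\chi(g)=0$. Summing proves (5.2).

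*Step 2: a bound along a separating cycle.* Since $a$ and $b$ are not adjacent, each edge $e$ borders a face $f_e\in I$. For $s\in(0,1)$, let $E_s$ be the set of edges of $G$ whose two faces $f,g$ satisfy $\psi(f)\le s<\psi(g)$. This set cuts $a$ from $b$ in $\Gamma$, so it contains a cycle $L$ of $G$ separating these two faces. Both faces are incident to $o$, so $L$ passes through $o$.

By Lemma 4.2 II, a dual path on which $h\le h(b)$ joins $b$ to $a$. It crosses $L$ at some edge $e'$, and then $h(f_{e'})\le h(b)$. By (4.5), $\log h$ changes by at most $A\,D(f_e)$ between the endpoints of any edge $e$. Walk along $L$ from $o$ to $e'$, and then step to $f_{e'}$. Since $h(o)=1$, this gives
$$-\log h(b)\le A\sum_{e\in E_s}D(f_e). \tag{5.3}$$

*Step 3: averaging.* Multiply (5.3) by $\min(s,1-s)$ and integrate over $s$. An edge $e$ belongs to $E_s$ for an interval of length $|\nabla\psi(e)|$. On that interval, $\min(s,1-s)\le\chi(f_e)+|\nabla\psi(e)|$. Thus
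$$-\tfrac14\log h(b)\le A\sum_e|\nabla\psi(e)|\,\chi(f_e)D(f_e)+A\sum_e|\nabla\psi(e)|^2D(f_e).$$
The first sum is at most $C\,\mathcal C$ by the Cauchy–Schwarz inequality and (5.2), since faces in $I$ have bounded degree. The second is at most $C\,\mathcal C$ by (4.4). This proves (5.1). $\square$

The dual form of Proposition 5.1 is a lower bound.

**Proposition 5.2.** Let $G$ be a finite connected plane graph with couplings in $[M^{-1},M]$, and let $u\neq v$ lie on a face $\Omega$. If all other faces satisfy (2.1), then $\langle\sigma_u\sigma_v\rangle\ge e^{-CR(u,v)}$.

*Proof.* Identify $u$ and $v$ through $\Omega$. This divides $\Omega$ into two faces $a,b$, which lie on a common face of the dual graph $\Gamma$.

Let $\gamma$ consist of the non-loop edges of $G$ at $u$. Inserting $\mu_\gamma$ has the effect of reversing $\sigma_u$. With $m=\langle\sigma_u\sigma_v\rangle_G$, duality therefore gives
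$$\langle\sigma_a\sigma_b\rangle_\Gamma=\frac{1-m}{1+m},\qquad\text{that is,}\qquad \mathcal K(\Gamma)=-\tfrac12\log m .$$

Unit flows from $u$ to $v$ in $G$ are exactly the gradients of functions on $\Gamma$ whose values at $a$ and $b$ differ by one. Hence $\mathcal C(\Gamma)=R_G(u,v)$, and Proposition 5.1 applies. $\square$

## 6. Proof of Theorem 2.1

The idea is to slit the graph along a line of current, so that $u$ and $v$ lie on a common face and the resistance grows by a bounded factor.

Let $i$ be the unit current from $u$ to $v$, so that $\sum_ei(e)^2=R:=R(u,v)$. At most $16R$ edges carry current larger than $\frac14$. Contract a spanning forest of these edges, and call the resulting graph $G_1$. Contraction preserves (2.1). Conditioning an edge to be open in the random-cluster representation gives $\langle\sigma_u\sigma_v\rangle_G\ge\tanh(J_e)\langle\sigma_u\sigma_v\rangle_{G/e}$. Hence
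$$\langle\sigma_u\sigma_v\rangle_G\ge(\tanh M^{-1})^{16R}\,\langle\sigma_u\sigma_v\rangle_{G_1}. \tag{6.1}$$
If $u$ and $v$ have been merged, the proof is complete.

Otherwise, remove the flow on loops and around directed cycles. We obtain an acyclic unit flow on $G_1$, bounded by $\frac14$, with energy at most $R$. Let $\pi$ be the path given by Lemma A.1. Cut the sphere along $\pi$: delete the edges of $\pi$, and split each inner vertex of $\pi$ into a left copy and a right copy. Let $G_2$ be the component of $u$. By Lemma A.1, $G_2$ contains $v$ and $R_{G_2}(u,v)\le4R$.

Every face of $G_2$ is an unchanged face of $G_1$, except the one containing the slit, and $u,v$ lie on that face. By Griffiths' inequalities and Proposition 5.2,
$$\langle\sigma_u\sigma_v\rangle_{G_1}\ge\langle\sigma_u\sigma_v\rangle_{G_2}\ge e^{-4CR}.$$
Together with (6.1), this proves the theorem. $\square$

## 7. Proof of Theorem 3.1

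Slitting $\Gamma$ lowers correlations, which is the wrong direction for an upper bound. We therefore first pass to a large branched cover, on which the effect of a slit is negligible.

Embed $\Gamma$ in the sphere. Choose a simple arc $\lambda$ from $a$ to $b$ that avoids the other vertices and crosses edges transversally, $\ell$ times in total. Let $\Gamma_n$ be the preimage of $\Gamma$ in the $n$-fold cyclic cover of the sphere branched at $a$ and $b$, with the lifted couplings. It is a plane graph in which $a$ and $b$ each have one preimage. Its other vertices still satisfy (3.1).

**Lemma 7.1.** For any finite connected plane graph with nonnegative couplings, $\mathcal K(\Gamma_2)\ge2\mathcal K(\Gamma)$.

The change of variables in the proof is the classical duplication trick of [8, 12]. For related inequalities between partition functions of covers, see [19].

*Proof.* Let $\eta_e=-1$ if $\lambda$ crosses $e$ an odd number of times, and $\eta_e=1$ otherwise. A configuration on $\Gamma_2$ is a pair $(\sigma,\sigma')$ of configurations on $\Gamma$ that agree at $a$ and $b$. Let $U\supseteq\{a,b\}$ be the set where the XOR spin $\sigma\sigma'$ equals $1$.

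The two lifts of an edge $e$ together contribute $2K_e\sigma_e$ to the exponent if both endpoints are in $U$. They contribute $2\eta_eK_e\sigma_e$ if both are in $U^c$, and $0$ otherwise. Thus
$$Z^{+\pm}_{\Gamma_2}=\sum_UZ^{+\pm}(U)\,Z^\eta(U^c),\qquad \big(Z^{+\pm}_\Gamma\big)^2=\sum_UZ^{+\pm}(U)\,Z(U^c).$$
The partition functions on the right are those of induced subgraphs with couplings $2K_e$, or $2\eta_eK_e$ in the case of $Z^\eta$.

Let $\nu$ be the probability measure proportional to $Z^{++}(U)Z(U^c)$, and put
$$r(U)=\frac{Z^{+-}(U)}{Z^{++}(U)},\qquad d(U)=\frac{Z^\eta(U^c)}{Z(U^c)} .$$
We have the following three properties.

* By Griffiths' inequalities, the logarithm of a ferromagnetic partition function is increasing and supermodular in the couplings. The edge set induced by $U\cap U'$ is the intersection of those induced by $U$ and $U'$, and the edge set induced by $U\cup U'$ contains their union. Isolated vertices contribute only modular terms. So $\nu$ satisfies the FKG lattice condition.
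* The function $r$ is decreasing, by Griffiths' inequalities.
* The function $d$ is positive and increasing. Indeed, $d(U)=\langle\mu_\gamma\rangle$ for $\gamma=\{\eta=-1\}$, in the model with zero coupling on every edge meeting $U$. By duality this is a two-point function on $\Gamma^*$, whose couplings increase with $U$.

The FKG inequality now gives
$$e^{-2\mathcal K(\Gamma_2)}=\frac{\nu(rd)}{\nu(d)}\le\nu(r)=e^{-4\mathcal K(\Gamma)}.\qquad\square$$

*Proof of Theorem 3.1.* Since $\Gamma_{2n}$ is the branched double cover of $\Gamma_n$, Lemma 7.1 gives $\mathcal K(\Gamma_n)\ge n\mathcal K(\Gamma)$ when $n$ is a power of two. Lifting the equilibrium potential gives $\mathcal C(\Gamma_n)\le n\,\mathcal C(\Gamma)$.

Delete from $\Gamma_n$ the edges crossed by one lift of $\lambda$, of which there are at most $\ell$. Each deletion changes $\mathcal K$ by at most $M$ and does not increase $\mathcal C$. Afterwards $a$ and $b$ lie on a common face. By Proposition 5.1,
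$$n\mathcal K(\Gamma)\le Cn\,\mathcal C(\Gamma)+\ell M .$$
Letting $n\to\infty$ proves the first bound,
$$\mathcal K(\Gamma)\le C\,\mathcal C(\Gamma). \tag{7.1}$$

For the second bound, let $V$ be the potential of the unit current, with $V(a)=0$ and $V(b)=R:=R(a,b)$. Then $|\nabla V|\le1$. Take $T=\max(2,4C)$, with $C$ as in (7.1). For $0\le j<\lfloor R/(T+1)\rfloor$, put $s_j=j(T+1)$ and $t_j=s_j+T$. Let $F_j$ be the set of edges having an endpoint with $V\in(s_j,t_j)$. These sets are disjoint.

By the maximum principle, $\{V\le s_j\}$ and $\{V\ge t_j\}$ are connected. Contract them to vertices $a_j,b_j$ and discard the resulting loops. We obtain a planar graph with edge set $F_j$. The current across each level of $V$ is one, so the truncation of $V$ to $[s_j,t_j]$ has energy at most $T$. The conductance between $a_j$ and $b_j$ is therefore at most $1/T$, and (7.1) bounds their correlation by $\frac14$.

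Wiring $a_j$ to $b_j$ changes random-cluster probabilities by a factor at most $2$. Hence, given all edges outside $F_j$, an open crossing of $F_j$ has probability at most $\frac12$. A connection from $a$ to $b$ crosses every $F_j$, so
$$\langle\sigma_a\sigma_b\rangle\le2^{-\lfloor R/(T+1)\rfloor}.\qquad\square$$

## 8. Proofs of the corollaries and of Proposition 2.4

**Proof of Corollaries 2.2 and 3.2.** By monotonicity, we may take the coupling at the endpoint of the stated range. Exhaust the tiling by closed disks $B_n$ bounded by cycles, and collapse $\partial B_n$ to a vertex $z_n$. This gives a finite graph on the sphere. No face gains sides, and no vertex other than $z_n$ changes degree. Moreover,
$$\langle\sigma_v\sigma_{z_n}\rangle\to\langle\sigma_v\rangle^+,\qquad R(v,z_n)\to R(v,\infty).$$
Apply Theorem 2.1 or Theorem 3.1. The remaining assertions follow from two standard facts. The Gibbs measure is unique exactly when $\langle\sigma_v\rangle^+=0$ for all $v$. Also, $\langle\sigma_v\rangle^+$ is the wired random-cluster probability that $v$ lies in an infinite cluster. $\square$

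**Proof of Corollary 2.3.** All bounded faces of the graph are triangles, and $u,v$ lie on the outer face. A uniformly random horizontal line defines a unit flow from $u$ to $v$, in which an edge carries the length of the corresponding vertical contact.

The edges leaving a square of side $s$ to the right contribute at most $s^2$ to the energy. An edge from $u$ to such a square contributes $s^2$. Since $\sum s^2=1$, Thomson's principle gives $R(u,v)\le2$. Apply Proposition 5.2. $\square$

**Proof of Proposition 2.4.** Subdivide each face of the 7-regular triangulation into $(9n)^2$ triangles. The resulting graph is non-amenable, and its vertices of degree 7 are at mutual distance at least $9n$. A ball $B=B(v,4n)$ thus contains at most one of them, and $|B|\le Cn^2$.

Any path from $v$ to distance $3n$ contains a vertex $w\in B(v,3n)$ such that $B(w,n)$ has no vertex of degree 7. That ball is isomorphic to a ball of the triangular lattice. Since $J<J_3$, the wired random-cluster probability of connecting its center to its boundary is at most $e^{-cn}$, with $c=c(J)>0$, by [7]. Hence $\langle\sigma_v\sigma_y\rangle_B\le Cn^2e^{-cn}$ for every $y\in\partial B$. The Simon–Lieb inequality [13, 20] gives
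$$\langle\sigma_v\rangle^+\le Cn^4e^{-cn}\sup_y\langle\sigma_y\rangle^+ .$$
For large $n$ this forces the supremum to vanish. $\square$

## Appendix A. A deterministic result about flows

**Lemma A.1.** Let $i$ be an acyclic unit flow from $u$ to $v$ on a finite connected plane graph, with $|i|\le\frac14$. There are a simple path $\pi$ from $u$ to $v$ and a flow $i'$ from $u$ to $v$ of strength $\frac12$, such that:

I. $|i'|\le|i|$, and $i'$ vanishes on the edges of $\pi$;

II. at each inner vertex of $\pi$, the net flux of $i'$ through the edges on either side of $\pi$ is zero.

Consequently, after cutting along $\pi$, the effective resistance between $u$ and $v$ is at most $4\sum_ei(e)^2$.

*Proof.* Orient the edges so that $i\ge0$. The divergence of $i$ is an integer at each vertex. So there is a function $\alpha$ from the faces to $\mathbb R/\mathbb Z$ that increases by $i(e)$ from the right of $e$ to its left. Let $I_e\subset\mathbb R/\mathbb Z$ be the corresponding arc, of length $i(e)$.

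For $t$ not a value of $\alpha$, put $i_t(e)=\mathbf 1\{t\in I_e\}$. Around a vertex, the arcs $I_e$ form a closed curve in $\mathbb R/\mathbb Z$, whose winding number is the divergence of $i$. Hence each $i_t$ is a unit flow from $u$ to $v$, and $i=\int i_t\,dt$.

Fix such a level $s$. Let $\pi$ be a directed simple path from $u$ to $v$ in the support of $i_s$, and put
$$i'=\int_{s+1/4}^{s+3/4}i_t\,dt .$$
If $e\in\pi$, then $I_e\subset(s-\frac14,s+\frac14)$. This proves I.

Let $w$ be an inner vertex of $\pi$, and lift the closed curve around $w$ to $\mathbb R$. An acyclic unit flow sends at most one unit through $w$. The lifted curve therefore has total variation at most $2$, and its range has length at most $1$.

Each of the two edges of $\pi$ at $w$ has a lift of $s$ in the interior of its arc. By the bound on the range, this is the same lift $\tilde s$ for both. So the portion of the curve on either side of $\pi$ begins and ends in $(\tilde s-\frac14,\tilde s+\frac14)$. It has zero net crossings of every lift of every $t\in(s+\frac14,s+\frac34)$, which proves II.

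By I and II, $2i'$ is a unit flow on the cut graph. The last assertion follows from Thomson's principle. $\square$
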